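# Second adjointness with an explicit linear threshold over every local field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bezrukavnikov and Kazhdan derive second adjointness from an equivariant map that agrees with an obvious matching of double cosets near infinity. We show that at level $n$ this agreement begins at distance $C_rn$ from the relevant walls, where $C_r$ is explicit and depends only on the relative semisimple rank $r$. This holds for every reductive group over every non-archimedean local field, with coefficients in any $\mathbb Z[1/p]$-algebra. The main step is a uniform linear bound on the support of cuspidal matrix coefficients. For general groups in positive characteristic, the best uniform bound was exponential in $n$.

## 1. Introduction

Let $F$ be a non-archimedean local field of residue characteristic $p$, with uniformizer $\varpi$ and $\operatorname{val}(\varpi)=1$. Let $G$ be the group of $F$-points of a connected reductive $F$-group. Fix a maximal split torus $S$ and a minimal parabolic $P_0=M_0U_0$ with $M_0=Z_G(S)$. Let $\Phi$ be the system of non-divisible roots, $\Delta$ its base, $W$ its Weyl group, and $r=|\Delta|$.

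Let $\mathfrak a$ be the real span of the coroots. Define the homomorphism $\nu:M_0\to\mathfrak a$ by $\beta(\nu(s))=\operatorname{val}\beta(s)$ for $s\in S$ and $\beta\in\Phi$. Call $m\in M_0$ dominant if $\nu(m)$ is dominant.

Fix a special vertex $o$ in the apartment of $S$, with maximal compact subgroup $K_0$. For an integer $n\ge1$, let $K=K_n=G_{o,n}$ be the Moy–Prasad subgroup. If $g\in K_0mK_0$ with $m$ dominant, put $\lambda(g)=\nu(m)$. Write $e_C$ for the Haar probability measure of a compact group $C$, and put
$$T_g=e_K\delta_ge_K,\qquad K_H=K\cap H .$$

For a standard parabolic $P=MU$ with opposite $\bar P=M\bar U$, let
$$X_P=(G/\bar U\times U\backslash G)/M,$$
with base point $x_P$. Let $\mathcal M(X_P)$ and $\mathcal H=\mathcal M(G)$ be the spaces of compactly supported measures that are smooth under $G\times G$.

### Previous results

For split $G$ and complex coefficients, Bezrukavnikov and Kazhdan construct a $G\times G$-map $B_P:\mathcal M(X_P)\to\mathcal M(G)$. They prove that it gives the counit of Bernstein's second adjunction [BK, Corollary 5.2, Theorem 6.3]. It matches $K$-double cosets beyond an unspecified threshold depending on $K$ [BK, Lemma 5.5]. The best results since then are the following.

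* Dat, Helm, Kurinczuk and Moss [DHKM] prove second adjointness over $\mathbb Z[1/p]$-algebras.
* Glazer, Lapid, Mao and Shusterman [GLMS, Theorems 1.1, 1.2, 1.7] prove linear bounds in $n$ for cuspidal supports and for second adjointness at finite level. They assume **characteristic zero** and complex coefficients. Their support bound uses motivic integration and gives no numerical constants. In algebraic families it contains a term $\operatorname{val}_F(N)$, which grows with the ramification of $F$.
* Aizenbud, Gourevitch, Kazhdan and Sayag [AGKS, Theorems A, C] obtain linear bounds in any characteristic, with constants **depending on the representation**. As they explain, the available bound that is uniform in the representation is Bernstein's, which is exponential in $n$.

Uniform linear support bounds were known earlier when all cuspidal representations are compactly induced [FLM]. See also [La] for $GL_d$.

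### New results

Put $c_0=1$. For $r\ge1$ put
$$c_r=(10r)^{5r},\qquad C_r=(10r)^{5r+3}.$$
Given $P$, call $m\in M_0$ *$n$-deep* if it is dominant and $\alpha(\nu(m))\ge C_rn$ for every simple root $\alpha$ occurring in $U$.

**Theorem A.** *Let $F$ and $G$ be arbitrary, with $r\geq 1$. Take coefficients in any commutative $\mathbb Z[1/p]$-algebra $R$.*

1. *There is a unique $G\times G$-map $B_P:\mathcal M(X_P)\to\mathcal M(G)$ such that*
$$B_P(e_{K_n}\delta_{x_Pm}\,e_{K_n})=e_{K_n}\delta_m\,e_{K_n}$$
*for all $n\ge1$ and all $n$-deep $m$.*
2. *For every smooth $RG$-module $V$ and every $n$-deep $a$ in the centre of $M$,*
$$V^{K_n}=\ker T_a\oplus\operatorname{im}T_a .$$
*The map $V\to V_U$ kills $\ker T_a$ and maps $\operatorname{im}T_a$ isomorphically onto $(V_U)^{K_n\cap M}$.*

For split $G$ and $R=\mathbb C$, this $B_P$ is the map of [BK], written in terms of measures.

For an irreducible cuspidal complex representation $\pi$, put $\Sigma_n(\pi)=\{g:\pi(e_{K_n}\delta_ge_{K_n})\ne0\}$.

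**Theorem B.** *For all $F$, $G$, $\pi$ and $n\geq 1$, we have $|\beta(\lambda(g))|<c_rn$ for all $g\in\Sigma_n(\pi)$ and $\beta\in\Phi$.*

These theorems remove the characteristic-zero hypothesis of [GLMS] and the dependence on $\pi$ in [AGKS, Theorem A]. They are also new in characteristic zero. The constants are explicit and do not depend on $F$, $p$, the ramification or $\dim G$, and Theorem A allows integral coefficients.

For split groups we also find the best slope. Let $\rho^\vee$ be the sum of the fundamental coweights. Write $x\preceq y$ if $y-x$ is a non-negative real combination of simple coroots.

**Theorem C.** *Let $G$ be split.*

1. *If $\pi^{K_{n_0}}\neq0$ and $n\ge n_0\geq 1$, then $\lambda(g)\preceq\bigl(2n+c_r(n_0+1)\bigr)\rho^\vee$ for all $g\in\Sigma_n(\pi)$.*
2. *If $G$ is adjoint and the residue field is large enough, there is a $\pi$ such that $2(n-1)\rho^\vee\in\lambda(\Sigma_n(\pi))$ for all $n\ge2$.*

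So the linear order in Theorems A and B is optimal, and the constant in Theorem B must grow with $r$. We do not claim that our values of $c_r$ and $C_r$ are close to optimal.

### Method

The proof of Theorem B is by induction on $r$.

Support bounds for Levi subgroups give stabilization for induced representations (§3). This step follows the Bruhat-filtration method of [FL] and [GLMS], which we redo to obtain explicit constants.

The new step goes in the opposite direction. Stabilization for induced representations gives a quantitative support theorem for the horospherical transform (§4). We apply it to the outermost layer of a cusp form (§5). This is inspired by the formula $\mathsf A=I_w\mathsf B^\star$ of [BK, Theorem 7.6] and by Helgason's support theorem.

## 2. Preliminaries

Assume $r\geq1$.

### Roots

Let $\omega_\alpha$ and $\omega_\alpha^\vee$ be the fundamental weights and coweights. Give $\mathfrak a$ the $W$-invariant inner product in which the shortest coroots of each component have length 1. Nonzero elements of the coroot lattice then have length at least 1.

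The tables of root systems give three facts: $|\omega_\alpha^\vee|^2\le2r$; a component of rank $r'$ has Coxeter number $<4r'$; and its index of connection is at most $r'+1$. Also $\omega_\alpha=2(\omega^\vee_\alpha,\cdot)/|\alpha^\vee|^2$. Hence
$$|\omega_\alpha|\le\kappa:=2\sqrt{2r},\qquad |\Phi^+|<2r^2,\qquad |W|\le(4r)^r,\qquad \operatorname{ht}\beta<4r .$$

Let $S_\varpi=\{y(\varpi):y\in X_*(S)\}$. Choose $z_\alpha\in S_\varpi$ with $\nu(z_\alpha)=a_\alpha\omega_\alpha^\vee$ and $1\le a_\alpha\le r+1$. Then
$$\omega_\alpha(\nu(z_\alpha))=|\omega_\alpha|\,|\nu(z_\alpha)|\le\kappa|\nu(z_\alpha)|\le8r^2. \tag{1}$$

### Bruhat–Tits theory

We use the following standard facts [BT, KP].

The root groups carry filtrations with $mU_{\beta,s}m^{-1}=U_{\beta,s+\beta(\nu(m))}$. We have $K_0\cap U_\beta=U_{\beta,0}$ and $K\supset U_{\beta,n}$. The group $K$ is pro-$p$ and normal in $K_0$, and $W$ has representatives in $K_0$.

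For every parabolic $MU\supset M_0$ we have $K=K_UK_MK_{\bar U}$. The group $K_U$ is the product of its intersections with the root groups, in any order. The groups $K_0\cap M$ and $K_M$ are the analogues of $K_0$ and $K$ for $M$.

Put $|g|=|\lambda(g)|=d(o,go)$, where $d$ is the distance in the reduced building. This function is symmetric and subadditive. The convexity theorems (see [BT, 4.4.4]) give
$$\lambda(gh)\preceq\lambda(g)+\lambda(h),\qquad \nu(m)\in\operatorname{conv}(W\lambda(g))\ \text{ if } g\in U_0mK_0,\ m\in M_0. \tag{2}$$

Now let $P=MU$ be the maximal standard parabolic attached to $\alpha\in\Delta$. For $m\in M$, write $m\in(K_0\cap M)m_0(K_0\cap M)$ with $\nu(m_0)$ dominant for $M$. Put
$$\lambda_M(m)=\nu(m_0),\qquad H(m)=\omega_\alpha(\lambda_M(m)).$$
Then $\lambda_M(m)\in W\lambda(m)$. The function $H$ is a positive multiple of $-\log\delta_P$, so it is a homomorphism with discrete image. Extend it to $G$ by $H(umk)=H(m)$. By (2), if $g=umk$ then
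$$|m|\le|g|,\qquad |u|\le2|g|,\qquad H(g)\le\omega_\alpha(\lambda(g)),\qquad |H(g)|\le|\omega_\alpha|\,|g|. \tag{3}$$

**Lemma 1.** *If $u\in U$, $m\in M$ and $\alpha(\lambda_M(m))\ge n+|u|$, then $mum^{-1}\in K$.*

*Proof.* Conjugation by $K_0\cap M$ preserves $U$, $K$ and $|\cdot|$. So we may assume $m\in M_0$ and $\nu(m)=\lambda_M(m)$.

Put $x_s=o+s\omega_\alpha^\vee$. Its stabilizer in $U$ is $\prod_\beta U_{\beta,-s\beta(\omega_\alpha^\vee)}$. Let $s\ge0$ be minimal such that $u$ fixes $x_s$.

Suppose $s>0$. By minimality, the segments $[x_s,o]$ and $u[x_s,o]=[x_s,uo]$ have different germs at $x_s$. These germs have the same type and lie in a common apartment. Their angle is therefore the angle between $\omega_\alpha^\vee$ and some $w\omega_\alpha^\vee\ne\omega_\alpha^\vee$. The CAT(0) law of cosines gives
$$|u|=d(o,uo)\ge s\,|\omega_\alpha^\vee-w\omega_\alpha^\vee|\ge s,$$
because the difference lies in the coroot lattice.

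Thus $s\le|u|$ in all cases. So $\nu(m)-s\omega_\alpha^\vee$ is dominant and has $\alpha$-value at least $n$. Every root of $U$ is then at least $n$ on it, and $mum^{-1}\in\prod U_{\beta,n}\subset K$. ∎

### Representations

If $m,m'$ are dominant, then $T_mT_{m'}=T_{mm'}$.

An element $z\in S_\varpi$ determines a parabolic $P_z=MU$ whose radical has the roots $\beta$ with $\beta(\nu(z))>0$. The element $z$ is central in $M$. Write $v\mapsto[v]$ for the map $V\to V_U$. Over any $\mathbb Z[1/p]$-algebra, the Iwahori decomposition gives the usual formulas for $v\in V^K$:
$$T_z^jv=e_{K_U}z^jv,\qquad [T_zv]=z[v],\qquad [v]=0\iff T_z^jv=0\text{ for some }j, \tag{4}$$
$$(V_U)^{K_M}=\bigcup_{j\ge0}z^{-j}[V^K]. \tag{5}$$

Except in §6, representations are complex, and $i_Q$ denotes normalized induction. We use the following classical facts, valid in every characteristic [Ren].

* Every irreducible representation is admissible and embeds in some $i_Q\sigma$ with $\sigma$ irreducible cuspidal.
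* Cuspidal matrix coefficients have compact support modulo the centre.
* *Separation:* a nonzero element of the Hecke algebra acts nontrivially in some irreducible representation.
* *Generic irreducibility:* for $\sigma$ irreducible cuspidal, $i_Q(\sigma\chi)$ is irreducible for $\chi$ in a nonempty Zariski-open set of unramified characters.
* The geometric lemma of Bernstein and Zelevinsky.

## 3. Stabilization for induced representations

**Proposition 2.** *Let $Q=LU_Q\supset M_0$ be a parabolic, possibly $G$. Let $\sigma$ be an irreducible cuspidal representation of $L$ that satisfies Theorem B with an integer constant $c\ge1$. Let $z\in S_\varpi$. If $f\in(i_Q\sigma)^K$ is killed by a power of $T=T_z$, then it is killed by $T^{2r^2(c+2)n}$.*

*Proof.* After conjugating, assume that $Q$ and $P=P_z=MU$ are standard. Represent $Q\backslash G/P$ by elements $w\in K_0$ lifting the Weyl elements of minimal length. Let $Z_d$ be the union of the cosets $QwP$ of length $<d$.

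Then $Z_0=\emptyset$ and $Z_{2r^2}=G$. The boundary of a coset of length $d$ lies in $Z_d$. By (4), $T$ preserves vanishing on $Z_d$. So it suffices to prove:

> If $f$ vanishes on $Z_d$ and is killed by a power of $T$, and $w$ has length $d$, then $T^{(c+2)n}f$ vanishes on $QwP$.

Put $Q'=w^{-1}Qw$ and $N'=w^{-1}\bar U_Qw$.

*Step 1.* We claim, as in [FL, Lemma 2], that
$$QwP\subset Qw(P\cap K_0)\ \cup\ Z_d(\bar U\cap K_0). \tag{6}$$

The group $I=\bar U_{0+}(P\cap K_0)=(P\cap K_0)\bar U_{0+}$ contains an Iwahori subgroup, so $G=\bigcup_{w'}Qw'I$. Thus any $g\in QwP$ lies in some $Qw'\bar u(P\cap K_0)$ with $\bar u\in\bar U_{0+}$. Absorbing root factors into $Q$, we may take $\bar u\in w'^{-1}\bar U_Qw'$.

The elements $w'z^{-j}\bar uz^j$ lie in $QwP$ and tend to $w'$. If $w'\ne w$, it follows that $w'\in Z_d$, and so $g\in Qw'I\subset Z_d(\bar U\cap K_0)$.

If $w'=w$, then $\bar u\in Q'P\cap N'$. This intersection equals $P\cap N'$. Indeed, the $P$-orbit of the base point in the flag variety $Q'\backslash G$ is irreducible of dimension $\dim(P\cap N')$. Its intersection with the open cell $N'$ contains the closed subvariety $P\cap N'$, so the two are equal. Hence $\bar u\in P\cap\bar U=1$, which proves (6).

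*Step 2.* The function $z^nf$ is right invariant under $\bar U\cap K_0$ and vanishes on $Z_d$. By (6), its restriction to $QwP$ is supported in $Qw(P\cap K_0)$. Also $z^n(U\cap K_0)z^{-n}\subset K_U$. So for $j\ge2n$, the restriction of $f_j:=T^jf=e_{K_U}z^jf$ to $QwP$ is supported in
$$C_w=Qw(M\cap K_0)K_U .$$

*Step 3.* Let $k\in M\cap K_0$ and $i\ge0$. Since $K_U=(K_U\cap Q')(K_U\cap N')$,
$$f_{2n+i}(wk)=\int_{K_U\cap Q'}\int_{K_U\cap N'}f_{2n}(wu_1z^i\,u_2'\,k)\,du_2\,du_1,\qquad u_2'=z^{-i}u_2z^i .$$

The integrand vanishes unless $u_2'\in Q'(M\cap K_0)K_U$. We have $Q'\cap P=(Q'\cap U)(Q'\cap M)$, so this condition gives $u'_2\in(Q'\cap U)(K_U\cap N')$. As $u_2'\in N'$, it forces $u_2'\in K_U$. In that case $u_2'$ can be dropped, by $K$-invariance. Therefore
$$f_{2n+i}(wk)=\gamma_i\,T'^{\,i}f_{2n}(wk),\qquad \gamma_i>0,$$
where $T'=e_{K_L}\delta_{wzw^{-1}}e_{K_L}$ acts on $\sigma^{K_L}$.

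If $wzw^{-1}$ is central in $L$, then $T'$ is invertible. Since $f_j=0$ for large $j$, we get $f_{2n}(wk)=0$. Otherwise some root of $L$ takes a nonzero integer value on $\nu(wzw^{-1})$, and $T'^{\,cn}=0$ by hypothesis.

In both cases $f_{(c+2)n}(wk)=0$. So $f_{(c+2)n}$ vanishes on $C_w$, and hence on $QwP$. ∎

## 4. A support theorem for the horospherical transform

In §§4–5 we assume Theorem B in semisimple rank less than $r$. It is vacuous in rank 0.

Fix $\alpha\in\Delta$, with maximal parabolic $P=MU$. Put
$$z=z_\alpha,\qquad \eta=H(z)=|\omega_\alpha||z|,\qquad \bar U(j)=z^jK_{\bar U}z^{-j},$$
$$N_0=2r^2(c_{r-1}+2)n,\qquad b=N_0+(4r)^r .$$
Then
$$n\le b\le10r^2c_{r-1}n. \tag{7}$$
For $r=1$ this is immediate. For $r\ge2$ it follows from $(4r)^r\le c_{r-1}$.

**Proposition 3.** *Let $\varphi\ne0$ be a compactly supported, right $K$-invariant function on $U\backslash G$. Let $h$ be the maximum of $H$ on its support. Then there are $k\in K_0$, $m\in M$ and an integer $j$ such that*
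$$H(m)\ge h-4\eta b,\qquad 4b<j\le5b,\qquad \int_{\bar U(j)}\varphi(m\bar uk)\,d\bar u\ne0 .$$

*Proof.* After a right translation by $K_0$, assume that $\varphi$ is nonzero somewhere on $M_h=\{m\in M:H(m)=h\}$.

*Step 1: a family of induced representations.* By separation, the operator
$$\int_{M_h}\delta_P(m)^{-1/2}\varphi(m)\,\sigma(m)^{-1}\,dm$$
is nonzero for some $\sigma=i^M_{Q\cap M}\sigma_0$. Here $Q\subset P$ is a standard parabolic and $\sigma_0$ is irreducible cuspidal. Non-vanishing is a Zariski-open condition on unramified twists of $\sigma_0$.

For $t>0$ put $\sigma_t=t^H\otimes\sigma$. By generic irreducibility, we may twist $\sigma_0$ so that $i_P\sigma_t$ and $i_{\bar P}\sigma_t$ are irreducible for all but finitely many $t$. Fix $x\in\sigma$ not killed by the operator above.

Let $\mathcal A$ be the ring of finite sums $\sum a_st^s$ with $s\in H(M)$. Write $\operatorname{ord}$ for the lowest exponent, also for vector-valued sums. Restriction to $K_0$ identifies $(i_P\sigma_t)^K$ with a finite-dimensional space $E$ independent of $t$. The formula
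$$v_\varphi(g)=\int_Mt^{-H(m)}\delta_P(m)^{-1/2}\varphi(mg)\,\sigma(m)^{-1}x\,dm \tag{8}$$
defines an element $v_\varphi\in E\otimes\mathcal A$ with $\operatorname{ord}v_\varphi=-h$.

*Step 2: a recurrence.* The element $z$ acts on $\sigma$ by a scalar $\sigma(z)$. Define an operator on $E$ by
$$Y=\delta_P(z)^{-1/2}\sigma(z)\,t^\eta\;T_{z^{-1}} .$$
By (3), its matrix entries lie in $\mathcal A$ and have exponents in $[0,2\eta]$. Normalize $\operatorname{vol}K_{\bar U}=1$. Then (4) and a change of variables give
$$(Y^jv)(1)=\int_{\bar U(j)}v(\bar u)\,d\bar u. \tag{9}$$

By the geometric lemma, $(i_P\sigma_t)_{\bar U}$ has a filtration with at most $|W|$ steps. On each step $z$ acts by a scalar $a\,t^{H(wzw^{-1})}$, where $a\ne0$ and $w\in W$ do not depend on $t$. So there is a polynomial
$$\Pi(X)=\prod_i(X-a_it^{s_i}),\qquad \deg\Pi\le|W|,\qquad 0\le s_i\le2\eta,$$
such that $\Pi(Y)E$ maps to zero in this Jacquet module. By (4), Proposition 2 and the induction hypothesis,
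$$Y^{N_0}\Pi(Y)=0 .$$

*Step 3: the degree of the intertwining operator.* For small $t$, the integral $(Jv)(g)=\int_{\bar U}v(\bar ug)\,d\bar u$ converges absolutely [Wa, IV.1]. It defines a nonzero intertwining operator $i_P\sigma_t\to i_{\bar P}\sigma_t$.

Write $\Pi=(X-1)^e\,\Pi_1$ with $\Pi_1(1)\ne0$ in $\mathcal A$. For $j\ge N_0$, the sequence $(Y^j\Pi_1(Y)v)(1)$ is a polynomial in $j$. By (9), it converges to $\Pi_1(1)(Jv)(1)$ for small $t$. It is therefore constant. Putting $\tilde J=\Pi_1(1)J$, we obtain
$$(\tilde Jv)(k)=\bigl(Y^j\Pi_1(Y)\,kv\bigr)(1)\qquad(j\ge N_0,\ k\in K_0). \tag{10}$$

Taking $j=N_0$ shows that the entries of $\tilde J$ on $E$ lie in $\mathcal A$ and have exponents in $[0,2\eta b]$.

The same argument applies at every level, with the same $\Pi_1$. So all matrix entries of $\tilde J$ lie in $\mathcal A$. Hence $\tilde J$ extends to an intertwining operator for all $t>0$, and it is nonzero for all but finitely many $t$.

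Now replace $(P,z,H,t)$ by $(\bar P,z^{-1},-H,t^{-1})$. This gives a generically nonzero family of intertwining operators $\tilde J':i_{\bar P}\sigma_t\to i_P\sigma_t$. Its entries on $K$-fixed vectors have exponents in $[-2\eta b,0]$.

*Step 4: inversion.* By irreducibility and Schur's lemma, $\tilde J'\tilde J$ is a nonzero scalar $\xi\in\mathcal A$. By Step 3, $\operatorname{ord}\xi\le2\eta b$. Therefore
$$\operatorname{ord}(\tilde Jv_\varphi)-2\eta b\ \le\ \operatorname{ord}(\xi v_\varphi)\ \le\ -h+2\eta b .$$
So $\operatorname{ord}(\tilde Jv_\varphi)(k)\le-h+4\eta b$ for some $k\in K_0$.

Apply (10) with $j=4b+1$, and then (9). The coefficients of $\Pi_1$ have non-negative order, and $\deg\Pi_1<b$. Hence for some $j$ with $4b<j\le5b$,
$$\operatorname{ord}\int_{\bar U(j)}v_\varphi(\bar uk)\,d\bar u\le-h+4\eta b .$$
Substituting (8) and exchanging the integrals proves the proposition. ∎

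## 5. Proof of Theorem B

Assume that $\Sigma=\Sigma_n(\pi)$ is nonempty. It is $K_0$-bi-invariant and compact modulo the centre. Define $\mu\in\mathfrak a$ by
$$\omega_\beta(\mu)=\max_{g\in\Sigma}\omega_\beta(\lambda(g))\qquad(\beta\in\Delta).$$
Fix $\alpha\in\Delta$ and keep the notation of §4. Put $h=\omega_\alpha(\mu)$ and $\theta=10b|z|$. We claim that
$$\alpha(\mu)<n+8\eta b+8\kappa\theta. \tag{11}$$
Suppose that this fails.

We have $\alpha=\sum_\beta\alpha(\beta^\vee)\omega_\beta$. The coefficients with $\beta\ne\alpha$ are non-positive and have sum at least $-3$. So for $x\in\mathfrak a$ and $s,s'\ge0$,
$$\bigl[\ \omega_\beta(x)\le\omega_\beta(\mu)+s\ \text{ for all }\beta,\quad \omega_\alpha(x)\ge h-s'\ \bigr]\ \Longrightarrow\ \alpha(x)\ge\alpha(\mu)-3s-2s'. \tag{12}$$

*Step 1: transfer to $U\backslash G$.* Let $\Omega=\{m\in M:\alpha(\lambda_M(m))\ge n\}$. Choose a dominant $m_0\in\Sigma\cap M_0$ with $H(m_0)=h$. By (12), $m_0\in\Omega$.

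Choose $K$-fixed vectors $v,v^\vee$ with $\langle\pi(m_0)v,v^\vee\rangle\ne0$. Let $G^1$ be the common kernel of the unramified characters of $G$, and put
$$f(g)=1_{m_0G^1}(g)\,\langle\pi(g)v,v^\vee\rangle .$$
This function is $K$-bi-invariant and has compact support contained in $\Sigma$. Define
$$\varphi(umk)=1_\Omega(m)f(mk)\qquad(u\in U,\ m\in M,\ k\in K_0).$$

This is well defined. Indeed, $\Omega$ is $(M\cap K_0)$-bi-invariant, and $m(U\cap K_0)m^{-1}\subset K$ for $m\in\Omega$ by Lemma 1.

The function $\varphi$ is right $K$-invariant and compactly supported on $U\backslash G$. By (3), the maximum of $H$ on its support is $h$, attained at $m_0$. Let $m,k,j$ be given by Proposition 3.

*Step 2: $\varphi(mg)=f(mg)$ whenever $|g|\le\theta$.* Write $g=um_1k_1$. By (3), $|m_1|\le\theta$ and $|u|\le2\theta$.

If $f(mg)=f(mm_1k_1)=0$, both sides vanish. Otherwise $m\in\Sigma g'$ for some $g'$ with $|g'|\le\theta$. Then (2) gives, for all $\beta\in\Delta$,
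$$\omega_\beta(\lambda_M(m))\le\omega_\beta(\mu)+\kappa\theta,\qquad \omega_\beta(\lambda_M(mm_1))\le\omega_\beta(\mu)+2\kappa\theta .$$
We also have $H(m)\ge h-4\eta b$ and $H(mm_1)\ge h-4\eta b-\kappa\theta$. By (12) and the failure of (11),
$$\alpha(\lambda_M(m))\ge n+5\kappa\theta\ge n+|u|,\qquad \alpha(\lambda_M(mm_1))\ge n .$$
So $mum^{-1}\in K$ by Lemma 1, and $mm_1\in\Omega$. Hence $f(mg)=f(mm_1k_1)=\varphi(mg)$.

*Step 3: contradiction.* Every $\bar u\in\bar U(j)$ satisfies $|\bar uk|\le2j|z|\le\theta$. By Step 2 and Proposition 3,
$$0\ne\int_{\bar U(j)}f(m\bar uk)\,d\bar u=\operatorname{vol}\bar U(j)\cdot1_{m_0G^1}(m)\,\bigl\langle\pi(mz^j)\,T_{z^{-1}}^j\pi(k)v,\ v^\vee\bigr\rangle .$$
The vector $T^j_{z^{-1}}\pi(k)v$ is $K$-fixed, so $mz^j\in\Sigma$. But $j>4b$, so
$$\omega_\alpha(\lambda(mz^j))\ge H(mz^j)\ge h-4\eta b+j\eta>h .$$
This contradicts the definition of $h$, and proves (11).

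*Step 4: the constant.* By (1), (7) and (11), every simple root $\alpha$ satisfies
$$\alpha(\mu)<n+88\kappa|z_\alpha|b\le705r^2b\le A:=7050\,r^4c_{r-1}n .$$
So $A\rho^\vee-\mu$ is dominant, and $\lambda(g)\preceq\mu\preceq A\rho^\vee$ for $g\in\Sigma$. If $\beta^+$ is the dominant conjugate of $\beta\in\Phi$, then
$$|\beta(\lambda(g))|\le\beta^+(\lambda(g))\le A\operatorname{ht}\beta^+<28200\,r^5c_{r-1}n\le c_rn .\qquad∎$$

## 6. Proof of Theorem A

Let $P=MU$ be any standard parabolic. Let $z$ be the product of the $z_\alpha$ over the simple roots in $U$. Put
$$T=T_z,\qquad N=2r^2(c_r+2)n,\qquad \bar U(j)=z^jK_{\bar U}z^{-j}.$$
Since $(r+1)N\le C_rn$, every $n$-deep element has the form $z^Nm'$ with $m'$ dominant.

### An identity in the integral Hecke algebra

**Lemma 4.** *In $\mathcal H_K=e_K\mathcal He_K$, with coefficients in $\mathbb Z[1/p]$, there are $y,y'$ with*
$$T^{N+1}y=T^N=y'T^{N+1}.$$

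*Proof.* Suppose $f\in\mathcal H_K$ and $T^jf=0$ for some $j$. By Theorem B and Proposition 2, $T^Nf$ acts by zero in every irreducible complex representation. So $T^Nf=0$, by separation.

Let $G$ act on $\mathcal H$ by left translation, and put $\mathcal E=e_{K_M}\mathcal H_Ue_K$. This is a right $\mathcal H_K$-module on which $z$ acts as an automorphism. By (5), it is the increasing union of the submodules $z^{-j}[\mathcal H_K]$. We claim that $\mathcal E=[\mathcal H_K]$.

We use [DHKM, Theorem 1.2 and Corollary 1.5(1)]. Over $\mathbb Z_\ell$ with $\ell\ne p$, they give:

* parabolic induction preserves finite generation;
* the $K$-fixed vectors of a finitely generated smooth module form a finitely generated module over the Bernstein centre.

The right $G$-module $e_{K_M}\mathcal H_U\cong C_c^\infty(K_MU\backslash G)$ is parabolically induced from a cyclic $M$-module. So $\mathcal E\otimes\mathbb Z_\ell$ is finitely generated over $\mathcal H_K\otimes\mathbb Z_\ell$. It therefore equals $z^{-j}[\mathcal H_K]\otimes\mathbb Z_\ell$ for some $j$. Applying $z^j$ gives $(\mathcal E/[\mathcal H_K])\otimes\mathbb Z_\ell=0$. This holds for all $\ell\ne p$, which proves the claim.

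Choose $y\in\mathcal H_K$ with
$$[y]=z^{-1}[e_K]. \tag{13}$$
By (4), $Ty-e_K$ is killed by a power of $T$, and hence by $T^N$. To get $y'$, apply the same argument to $\bar P$ and $z^{-1}$, and then apply the anti-involution $g\mapsto g^{-1}$. ∎

This is the only use of [DHKM]. Over $\mathbb C$, the two finiteness statements are classical theorems of Bernstein.

### Proof of part 2

Let $V$ be a smooth $RG$-module. By Lemma 4, the kernel and image of $T^j$ on $V^K$ do not depend on $j\ge N$. Hence
$$V^K=\ker T^N\oplus V^K_*,\qquad V^K_*:=T^NV^K,$$
and $T$ is bijective on $V_*^K$.

By (4), the kernel of $V^K\to V_U$ is $\ker T^N$, and $z[V^K]=[V^K]$. By (5), the map $V^K_*\to(V_U)^{K_M}$ is therefore bijective. Call its inverse $s_K$.

Let $a$ be $n$-deep and central in $M$. Then $az^{-N}$ is dominant, and so is $z^ja^{-1}$ for large $j$. So the kernel and image of $T_a$ lie between those of $T^N$ and $T^j$. This proves part 2.

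### Proof of part 1

We use Bernstein's completion argument [Be]. Let $\hat V=\varprojlim V^{K_n}$, with transition maps $e_{K_n}$. The group $G$ acts on $\hat V$, and each element of $\mathcal H$ maps $\hat V$ to $V$.

**Claim.** *For each $\phi\in V_U$ there is a unique $\bar U$-invariant $s(\phi)\in\hat V$ such that $[e_\Gamma s(\phi)]=e_{\Gamma\cap M}\phi$ for every open pro-$p$ subgroup $\Gamma$ that has an Iwahori decomposition with respect to $(P,\bar P)$.*

*Uniqueness.* We have $e_Ke_{\bar U(N)}=T^N\delta_{z^{-N}}$. So $\bar U$-invariance forces $e_Ks(\phi)\in V_*^K$. Thus $e_Ks(\phi)$ must equal $v_K:=s_K(e_{K_M}\phi)$.

*Existence.* Fix $K$ and $\bar u\in\bar U$. Take $K'=K_{n'}\subset K\cap\bar u^{-1}K\bar u$.

For every $j$ we can write $v_{K'}=e_{K'}w$ with $w$ fixed by $z^jK'z^{-j}$, and then $[w]=[v_{K'}]$. For large $j$, the vector $w$ is fixed by $\bar u$ and by $\bar U(N)$. Hence
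$$e_K\bar u\,v_{K'}=e_K\bar u\,w=e_Kw\in V^K_*,\qquad [e_Kw]=e_{K_M}[w]=e_{K_M}\phi .$$
So $e_K\bar u\,v_{K'}=v_K$. Thus $(v_K)_K$ is a $\bar U$-invariant element $s(\phi)$ of $\hat V$.

Given $\Gamma$, choose $K\subset\Gamma$. Then $e_\Gamma=e_{\Gamma\cap P}\,e_K\,e_{\Gamma\cap\bar U}$. So $[e_\Gamma s(\phi)]=[e_{\Gamma\cap P}v_K]=e_{\Gamma\cap M}\phi$. This proves the claim.

By uniqueness, $s$ is linear, $M$-equivariant and natural in $V$. Take $V=\mathcal H$, and consider the map
$$f_1\otimes f_2\longmapsto f_1\cdot s([f_2])\in\mathcal H .$$
It commutes with left translation of $f_1$ and right translation of $f_2$. It is unchanged when $(f_1,f_2)$ is replaced by
$$(f_1\delta_{\bar u},f_2),\qquad (f_1,\delta_uf_2),\qquad\text{or}\qquad (f_1\delta_m,\delta_{m^{-1}}f_2),$$
for $\bar u\in\bar U$, $u\in U$ and $m\in M$. The quotient of $\mathcal H\otimes\mathcal H$ by these relations is $\mathcal M(X_P)$, via $f_1\otimes f_2\mapsto f_1\delta_{x_P}f_2$. This defines $B_P$.

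If $m$ is $n$-deep, then $T_m\in T^N\mathcal H$. The Iwahori decomposition gives $e_K\delta_{x_Pm}e_K=e_K\delta_{x_P}T_m$. Therefore
$$B_P(e_K\delta_{x_Pm}e_K)=s_K([T_m])=T_m .$$

It remains to prove uniqueness. By (13), $[e_K]=[T^jy^j]$ for every $j\geq 1$, so
$$e_K\delta_{x_P}e_K=(e_K\delta_{x_Pz^j}e_K)\,y^j .$$
As $K$ varies, these measures generate $\mathcal M(X_P)$. So a $G\times G$-map is determined by its values on $e_K\delta_{x_Pz^j}e_K$ for each $K$ and all large $j$. This proves uniqueness. By [BK, Lemma 5.5], it also identifies $B_P$ with the map of [BK] in their setting. ∎

## 7. Proof of Theorem C

### Part 1

We combine Theorem B with the descent method of Moy–Prasad and DeBacker [MP, De].

For points $x,y$ of the reduced building, let $\vec d(x,y)$ be the dominant representative of $x-y$ in a common apartment. It satisfies the triangle inequality for $\preceq$, and $\vec d(o,go)=\lambda(g)$. The set $\mathfrak B(a)=\{y:\vec d(o,y)\preceq a\rho^\vee\}$ is compact.

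We use the following part of the theory of unrefined minimal $K$-types [MP].

> Let $s$ exceed the depth of $\pi$. Then every character of the abelian group $G_{y,s}/G_{y,s+}$ occurring in $\pi$ is degenerate. Consequently, for some apartment through $y$ and some positive system, it is trivial on the torus part and on the positive root groups of $G_{y,s}$.

Since $K_{n_0}=G_{o,(n_0-1)+}$, the depth of $\pi$ is at most $n_0-1$. Call $s\in[n_0-1,n-1]$ *good* if
$$\pi^{K_n}\subset\sum_{y\in\mathfrak B(n-1-s)}\pi^{G_{y,s+}} .$$
The value $n-1$ is good. Let $s$ be the infimum of the good values. We have $G_{y',s'+}\supset G_{y,s+}$ for $(y',s')$ near $(y,s)$. So $s$ is good, by compactness of $\mathfrak B(n-1-s)$.

Suppose $s>n_0-1$. Take an eigenvector of $G_{y,s}$ in $\pi^{G_{y,s+}}$, with an apartment and a positive system as above. Put $y'=y+\varepsilon\rho^\vee$, using that positive system.

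For small $\varepsilon>0$, the group $G_{y',(s-\varepsilon)+}$ is generated by $G_{y,s+}$ together with the torus part and positive root groups of $G_{y,s}$. So it fixes the eigenvector. Since $\pi^{K_n}$ is finite-dimensional, only finitely many eigenvectors are needed. Hence $s-\varepsilon$ is good, a contradiction. So $n_0-1$ is good.

Every $y$ lies in a closed alcove having a vertex of the form $g_1o$. Then $\vec d(y,g_1o)\preceq\rho^\vee$ and $g_1K_{n_0+1}g_1^{-1}\subset G_{y,(n_0-1)+}$. Thus
$$\pi^{K_n}\subset\sum_{\lambda(g_1)\preceq n\rho^\vee}\pi(g_1)\,\pi^{K_{n_0+1}},$$
and likewise for $\pi^\vee$.

So each $g\in\Sigma_n(\pi)$ lies in $g_2\,\Sigma_{n_0+1}(\pi)\,g_1^{-1}$ for some $g_1,g_2$ with $\lambda(g_i^{\pm1})\preceq n\rho^\vee$. Theorem B gives $\lambda\preceq c_r(n_0+1)\rho^\vee$ on $\Sigma_{n_0+1}(\pi)$. Now apply (2).

### Part 2

Let $\mathbb F_q$ be the residue field. Let $N^\pm\subset G(\mathbb F_q)$ be the products of the root groups of height $\geq2$ and of height $\leq-2$, respectively. We first find an irreducible cuspidal representation $\tau$ of $G(\mathbb F_q)$ with $\tau(e_{N^+}e_{N^-})\ne0$.

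The Bessel functions of the constituents of the Gelfand–Graev representation are linearly independent. Those supported off the big cell span a space of dimension at most $|W|q^{r-1}$. Indeed, for $w\ne w_0$, a simple root $\alpha$ with $w\alpha>0$ imposes an equation on the torus coordinate.

On the other hand, take the characters in general position of an elliptic torus. For large $q$, they give at least a constant times $q^r$ cuspidal constituents [DL, Theorems 8.3, 10.7]. So some cuspidal $\tau$ has a Bessel function that is nonzero on the big cell. This implies $\tau(e_{N^+}e_{N^-})\ne0$.

Let $\pi=\text{c-Ind}_{K_0}^G\tau$, which is irreducible and cuspidal. Put $a=\rho^\vee(\varpi)^{n-1}$. The Iwahori decomposition gives
$$\delta_{a^{-1}}T_{a^2}\,\delta_{a^{-1}}=e_{a^{-1}K_{U_0}a}\;e_{K_S}\;e_{aK_{\bar U_0}a^{-1}} .$$

A matrix coefficient of $\tau$, extended by zero from $K_0$, is a matrix coefficient of $\pi$. Integrate it against this measure. A product $ut\bar u$ with $u\in U_0$, $t\in K_S$ and $\bar u\in\bar U_0$ lies in $K_0$ exactly when $u,\bar u\in K_0$. For $n\ge2$, the intersections of the two outer groups with $K_0$ reduce onto $N^+$ and $N^-$.

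The integral is therefore a positive multiple of the corresponding coefficient of $\tau(e_{N^+}e_{N^-})$. Hence $a^2\in\Sigma_n(\pi)$, and $\lambda(a^2)=2(n-1)\rho^\vee$. ∎

## References

* [AGKS] A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag, *Effective results in representation theory of reductive groups over local fields*, arXiv:2611.04659.
* [Be] J. Bernstein, *Second adjointness for representations of reductive p-adic groups*, unpublished manuscript, 1987.
* [BK] R. Bezrukavnikov, D. Kazhdan, *Geometry of second adjointness for p-adic groups*, Represent. Theory 19 (2015).
* [BT] F. Bruhat, J. Tits, *Groupes réductifs sur un corps local I*, Publ. Math. IHÉS 41 (1972).
* [De] S. DeBacker, *Homogeneity results for invariant distributions of a reductive p-adic group*, Ann. Sci. ÉNS 35 (2002).
* [DHKM] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Finiteness for Hecke algebras of p-adic groups*, J. Amer. Math. Soc. 37 (2024); arXiv:2203.04929.
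* [DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
* [FL] T. Finis, E. Lapid, *On the analytic properties of intertwining operators II: local degree bounds and limit multiplicities*, arXiv:1705.08191.
* [FLM] T. Finis, E. Lapid, W. Müller, *On the degrees of matrix coefficients of intertwining operators*, Pacific J. Math. 260 (2012).
* [GLMS] I. Glazer, E. Lapid, Z. Mao, M. Shusterman, *Linear support bounds for supercuspidal matrix coefficients of p-adic groups*, arXiv:2611.27688.
* [KP] T. Kaletha, G. Prasad, *Bruhat–Tits theory: a new approach*, Cambridge University Press, 2023.
* [La] E. Lapid, *On the support of matrix coefficients of supercuspidal representations of the general linear group over a local non-archimedean field*, arXiv:1802.07154.
* [MP] A. Moy, G. Prasad, *Unrefined minimal K-types for p-adic groups*, Invent. Math. 116 (1994); *Jacquet functors and unrefined minimal K-types*, Comment. Math. Helv. 71 (1996).
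* [Ren] D. Renard, *Représentations des groupes réductifs p-adiques*, Société Mathématique de France, 2010.
* [Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques (d'après Harish-Chandra)*, J. Inst. Math. Jussieu 2 (2003).
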